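\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=20mm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\setlist{itemsep=2pt,topsep=4pt}
\begin{document}
\title{Hamilton cycles in vertex-transitive graphs without short cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that there is an absolute constant $C$ such that every connected $4$-regular vertex-transitive graph on $n$ vertices with girth at least $C\log\log n$ has a Hamilton cycle. The same holds for every connected Cayley graph of degree at least four. In a Cayley graph it even suffices that two of the generators satisfy no relation of length less than $C\log\log n$. This confirms Lov\'asz's conjecture for a broad class of bounded-degree graphs, with no assumption on expansion or on the structure of the group.
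\end{abstract}

\section{Introduction}
A graph is \emph{vertex-transitive} when any vertex can be mapped to any other by an automorphism. Lov\'asz~\cite{Lov} asked in 1969 for a connected vertex-transitive graph without a Hamilton path, and none has been found. It is conjectured, more strongly, that all but finitely many such graphs have a Hamilton cycle, and that every connected Cayley graph on at least three vertices has one.

One line of work looks for long cycles. Babai's bound $\Omega(\sqrt n)$~\cite{Bab} was improved in a series of recent papers, among them~\cite{DeV,NSTW,BCPS,LM}. Ma and Zhao~\cite{MZ} then found a cycle of length $\Omega(n)$ in every connected vertex-transitive graph, and one of length $(1-d^{-1/100})n$ when the degree $d$ is large; see also~\cite{CHS}. These arguments discard vertices and do not produce spanning cycles.

A second line of work finds Hamilton cycles under further hypotheses. Some concern the group, as for abelian groups~\cite{Mar} and $p$-groups~\cite{Wit}. Others ask for a large degree: linear degree suffices for vertex-transitive graphs~\cite{CHM}, and degree $n^{1-c}$ suffices for Cayley graphs~\cite{BDMP}. The Hamiltonicity theorems for expanders of Dragani\'c, Montgomery, Munh\'a Correia, Pokrovskiy and Sudakov~\cite{DMMPS} and of Brada\v{c} and Janzer~\cite{BJ} need both expansion and a large degree.

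We obtain Hamilton cycles already in degree four, from a purely local hypothesis.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that a connected graph on $n$ vertices with girth at least $C\log\log n$ has a Hamilton cycle, provided that it is either a $4$-regular vertex-transitive graph or a Cayley graph of degree at least four.
\end{theorem}

In bounded degree, the hypothesis only says that balls with polylogarithmically many vertices are trees. It allows very poor expanders, including graphs of diameter $n/(\log n)^{O(1)}$. It also holds for almost all Cayley graphs of symmetric groups on two generators (Corollary~\ref{cor:random}).

The theorem does not settle Lov\'asz's conjecture. In particular, it says nothing about cubic graphs, and the question in~\cite{MZ} whether every connected vertex-transitive graph has a cycle of length $(1-o(1))n$ remains open.

\subsection{A general criterion for Hamiltonicity}
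Only four of the edges at each vertex have to satisfy the girth condition.

\begin{theorem}\label{thm:general}
There is an absolute constant $C$ with the following property. Let $G$ be a connected graph on $n$ vertices and let $\Gamma$ be a transitive group of automorphisms of $G$. If $G$ has a $\Gamma$-invariant $4$-regular spanning subgraph of girth at least $C\log\log n$, then $G$ has a Hamilton cycle.
\end{theorem}

The subgraph need not be connected. Thus a connected Cayley graph is Hamiltonian as soon as two of its generators satisfy no nontrivial relation of length less than $C\log\log n$, whatever the other generators are. We deduce Theorem~\ref{thm:general} from the following statement about a single component.

\begin{theorem}\label{thm:terminals}
There is an absolute constant $C_0$ such that the following holds for all large $n$. Let $H$ be a connected $4$-regular vertex-transitive graph with at most $n$ vertices and girth at least $C_0\log\log n$. Let $Z\subseteq V(H)$ be a possibly empty set of even size at most $\log^4n$, with pairwise distances at least $C_0\log\log n$. If $H$ is bipartite, suppose that each side contains half of $Z$. Then for every perfect matching $N$ on $Z$, the graph $H+N$ has a Hamilton cycle containing $N$.
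\end{theorem}

\paragraph{Notation.}
Logarithms are natural, and we write $\Lambda=\log n$ and $\lambda=\log\log n$. We always assume that $n$ is large, since for bounded $n$ the girth hypotheses are void once $C$ is large. The distance between $u$ and $v$ is $d(u,v)$, and a shortest path is a \emph{geodesic}. In a graph of girth $g$, every closed walk of length less than $g$ is even, and every non-backtracking walk of length less than $g/2$ is the unique geodesic between its ends. In a $4$-regular graph, a ball of radius $j$ has at most $2\cdot3^j$ vertices. A red--blue colouring of a path or cycle is \emph{alternating} if consecutive edges have different colours.

\subsection{Proof outline}
Suppose for simplicity that $Z=\emptyset$. We colour the edges of $H$ red and blue so that every vertex meets two red edges and the red graph is connected. The starting point is Petersen's observation that one can split the edges at each vertex into two pairs and colour the resulting trails alternately. We want to colour the trails at random, but they may be few and very long. So we first embed a sparse \emph{scaffold} with two parts.

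The first part is an \emph{absorber}. The trails are cut at designated vertices of the absorber into \emph{blocks} of polylogarithmic length, and these are coloured independently. The resulting errors in the red degrees are then corrected exactly, using the absorber and a small random set of reserved blocks.

The second part is a chain of \emph{hubs}. Each hub can merge two red cycles that pass through it without losing a vertex. A red path through the randomly coloured blocks behaves like a random walk, so it soon meets a hub. The local lemma turns this into a colouring in which every red cycle meets a hub, however the correction is made.

The plan of first covering the graph by long cycles and then merging them is that of Ma and Zhao~\cite{MZ}, although we use none of their results. Our hubs are a variant of Montgomery's absorbers~\cite{Mon}, and the merging argument goes back to Kotzig~\cite{Kot}. Expansion is replaced by a standard entropy estimate for random walks, as in~\cite{BDKY}. The combination of cut sampling with a flow theorem follows Karger~\cite{Kar} and Asadpour, Goemans, M\k{a}dry, Oveis Gharan and Saberi~\cite{AGMOS}.

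\paragraph{Organization.}
Section~\ref{sec:connect} shows how to add many well-separated paths to a sparse subgraph. Section~\ref{sec:main} proves Theorem~\ref{thm:terminals}, and Section~\ref{sec:vt} deduces Theorems~\ref{thm:general} and~\ref{thm:main}. Section~\ref{sec:remarks} contains an application and some open problems.

\section{Connecting paths}\label{sec:connect}
In this section and the next, $H$ is a connected $4$-regular vertex-transitive graph with at most $n$ vertices and girth $g$.

\subsection{Probabilistic tools}
The first lemma is the Lov\'asz local lemma, together with the bound on the conditional distribution from~\cite{HSS}. It follows by giving each bad event $A$ the weight $2\Pr(A)$.

\begin{lemma}\label{lem:lll}
Consider finitely many independent random variables and finitely many bad events, each determined by a nonempty set of the variables. For a variable $x$, let $\theta_x$ be the sum of the probabilities of the bad events that involve $x$. For an event $E$, let $\theta(E)$ be the sum of $\theta_x$ over the variables that determine $E$. Suppose that $\theta(A)\le1/4$ for every bad event $A$. Then with positive probability no bad event occurs. Conditioned on this, every event $E$ has probability at most $e^{4\theta(E)}\Pr(E)$.
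\end{lemma}

A connected weighted graph with $m$ vertices and minimum cut $c$ has at most $m^{2j}$ cuts of weight at most $jc$, for every integer $j\ge1$~\cite{Kar}. Summing over $j$ gives the next lemma.

\begin{lemma}\label{lem:cuts}
Suppose that every cut of a connected weighted multigraph on at most $2n$ vertices has weight at least $\Lambda^{3/2}$. Then $\sum_S e^{-\omega(S)}\le n^{-2}$, where $S$ ranges over the nonempty proper vertex sets and $\omega(S)$ is the weight of the corresponding cut.
\end{lemma}

The \emph{lazy walk} on a $4$-regular graph stays put with probability $1/2$ and otherwise moves to a random neighbour.

\begin{lemma}\label{lem:tv}
Let $p_t(x)$ be the law at time $t$ of the lazy walk from $x$ on a connected $4$-regular vertex-transitive graph with at most $2n$ vertices. Then
\[
\|p_t(x)-p_t(y)\|_{\rm TV}\le4\,d(x,y)\sqrt{\log(2n)/t}.
\]
\end{lemma}
\begin{proof}
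The entropy $h_j$ of $p_j(x)$ does not depend on $x$. Since $h_0=0$ and $h_t\le\log(2n)$, some $1\le j\le t$ has $h_j-h_{j-1}\le\log(2n)/t$. This difference is the average of the relative entropy of $p_{j-1}(y)$ with respect to $p_j(x)$, where $y$ is the position after one step from $x$. The vertex $x$ and each of its neighbours have weight at least $1/8$ in this average. By Pinsker's inequality, $p_{j-1}(y)$ is within $2\sqrt{\log(2n)/t}$ of $p_j(x)$ for each such $y$. The lemma follows from the triangle inequality, because total variation distance does not increase with time.
\end{proof}

\subsection{Probes}
Let $\rho\le g/10$. A subgraph $W\subseteq H$ is \emph{$\rho$-convex} if it contains the geodesic between any two of its vertices at distance at most $\rho$. It is \emph{$(\rho,\kappa)$-sparse} if, in addition, every ball of radius $\rho$ contains at most $\kappa$ of its vertices.

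A \emph{stub} is a directed edge that starts in $W$ and is not an edge of $W$. A directed edge is \emph{free} if every path of length at most $\rho/2$ that begins with it avoids $W$ after its first vertex. Every stub is free. Every vertex $v\notin W$ also starts a free edge, because the vertices of $W$ within distance $\rho/2$ of $v$ lie in a single branch at $v$.

Until the end of Lemma~\ref{lem:round}, we fix a $(\rho,\kappa)$-sparse subgraph $W$ and a number $D$ such that
\begin{equation}\label{eq:range}
1\le\kappa\le\Lambda\le D,\qquad 2000\log D\le\rho\le\min\{\Lambda,g/10\}.
\end{equation}
Put $t=\lceil4D^4\rceil$, $r=\lfloor\rho/10^4\rfloor$ and $\eta=e^{-\rho/100}$, so that $\eta\le D^{-20}$.

A \emph{probe} from a directed edge $e$ consists of a \emph{stem}, which is a uniformly random path of length $\lfloor\rho/4\rfloor$ beginning with $e$, followed by a \emph{tail}, which is a lazy walk of $t$ steps. The end of the stem is any given vertex with probability at most $3^{1-\lfloor\rho/4\rfloor}$. By Kesten's theorem~\cite{Kes}, the lazy walk on the $4$-regular tree has spectral radius less than $0.94$. Hence $\lfloor\rho/4\rfloor$ lazy steps in $H$ reach any given vertex with probability at most $0.94^{\lfloor\rho/4\rfloor}$. Both bounds are less than $\eta/(2\cdot3^{20r})$. We need two consequences.

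First, let $X$ be a multiset of vertices with at most $k$ elements in every ball of radius $2\rho/3$. Then
\begin{equation}\label{eq:hit}
\mathbb E\,\bigl|\{(j,x):x\in X,\ \text{the tail is within distance $20r$ of $x$ at time $j$}\}\bigr|\le(t+1)k\eta.
\end{equation}
For $j\le\rho/4$, the tail is within distance $\rho/2$ of the start of $e$, and the bound for the end of the stem persists because the lazy walk is doubly stochastic. For larger $j$, condition on the position $\lfloor\rho/4\rfloor$ steps earlier.

Second, call a probe \emph{straight} if its positions at any two times that differ by at least $g/2$ have distance more than $20r$. The same conditioning shows that a probe fails to be straight with probability at most $(t+\rho)^2\eta$. The vertices within distance $9r$ of a straight probe induce a tree. Indeed, lift the probe to the universal cover. If two vertices within distance $9r$ of the lift have equal or adjacent images, then their distance in the cover is less than $g/2+18r<g-1$. So they are themselves equal or adjacent.

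\begin{lemma}\label{lem:couple}
There are random pairs of straight probes as follows. In both cases, each outcome of either probe has at most twice the probability that it has for an ordinary probe.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Given two free edges whose starts have distance at most $D$, the probes begin with these edges and end at the same vertex. Each tail has distance more than $20r$ from $W$ and from the other stem.
\item Given one free edge, and provided that $H$ has an odd cycle of length at most $D$, the probes begin with this edge and have the same stem. Their tails have distance more than $20r$ from $W$, end at the same vertex, and traverse numbers of edges of different parity.
\end{enumerate}
\end{lemma}
\begin{proof}
For (i), choose the stems independently. Their ends have distance at most $2D$. By Lemma~\ref{lem:tv}, the tails can be coupled to end at the same vertex with probability at least $3/4$. Each probe is independent of the other stem, so by the estimates above the remaining requirements fail with probability $o(1)$. Condition on all the requirements.

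For (ii), choose one stem and argue in the same way in the bipartite double cover of $H$, starting the tails from the two lifts of the end of the stem. The cover is connected and vertex-transitive, and these lifts have distance at most $D$.
\end{proof}

\subsection{Adding paths}
\begin{lemma}\label{lem:round}
Each of the following operations can be carried out so that the resulting graph is $(\rho/10^5,\rho\kappa)$-sparse. The added pieces have length at most $D^5$, and apart from the ends of the paths they are disjoint from $W$ and from one another.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Given disjoint pairs of stubs, each with distinct starts at distance at most $D$, add for each pair a path that has the two stubs as its end edges.
\item Given a set of stubs, and provided that $H$ has an odd cycle of length at most $D$, add for each stub an odd cycle within distance $D^5$ of it.
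\end{enumerate}
\end{lemma}
\begin{proof}
For each request, independently, take a pair of probes from Lemma~\ref{lem:couple}. Two requests \emph{conflict} if a tail of one comes within distance $20r$ of a probe of the other.

Fix a request. At most $8\kappa$ probes have a stem that can end at a given vertex. By double stochasticity, the expected number of visits of the other tails to the $20r$-neighbourhood of the two fixed probes is therefore $O(\kappa t^2\eta)$. The other stems have at most $4\kappa\rho$ vertices in each ball of radius $2\rho/3$. By~\eqref{eq:hit}, the two fixed tails come close to $O(\kappa\rho t\eta)$ of them in expectation. Both quantities are $o(1)$, so Lemma~\ref{lem:lll} gives an outcome without conflicts.

For (i), erase the backtracks from the two probes of a request to obtain paths $P_1,P_2$. Let $P_i^*$ be the final segment of $P_i$ that lies on the tail; it begins at a vertex of the stem. Let $u$ be the first vertex of $P_1^*$ within distance $2r$ of $P_2^*$. It is not the first vertex of $P_1^*$, so this distance is exactly $2r$. Let $R$ be a shortest path from $u$ to $P_2^*$. The piece follows $P_1$ to $u$, then $R$, and then $P_2$ backwards.

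We check that the union of $W$ and all the pieces is $r$-convex. Take two of its vertices at distance at most $r$. Suppose first that each lies in $W$ or on one of the initial segments $P_i-P_i^*$. Follow these segments back to $W$. The two vertices reached have distance at most $\rho$, so their geodesic lies in $W$. Unless the original vertices are on the same segment, the segments and this geodesic form a short non-backtracking walk, which is the required geodesic. This also shows that the segments are internally disjoint. Otherwise one of the vertices is within distance $2r$ of a tail, so both belong to the same piece. By Lemma~\ref{lem:couple} and the choice of $u$, both lie on $P_1\cup R$ or both lie on $P_2\cup R$. These two parts of the piece are paths in the tree around the corresponding probe, so they contain the geodesic.

For (ii), erase the backtracks from the two tails. This gives paths $P_1,P_2$ from a common start $y$ to a common end, with lengths of different parity. Let $T$ be the tree induced by the vertices within distance $9r$ of $P_2$. Label each $u\in P_1$ within distance $2r$ of $P_2$ by $d_{P_1}(y,u)+d_T(y,u)$ modulo $2$. Two labelled vertices joined by a subpath of $P_1$ inside $T$ have the same label, whereas the ends of $P_1$ have different labels. So there is a subpath $P_1[u,u']$ with differently labelled ends and a nonempty, unlabelled interior.

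Let $R,R'$ be shortest paths from $u,u'$ to $P_2$. They have length $2r$. If they came within distance $r$ of each other, then $d(u,u')\le5r$. By straightness $P_1[u,u']$ would be a geodesic, and it would lie in $T$, which is impossible. Hence $P_1[u,u']$, $R$, $R'$ and a subpath of $P_2$ form a cycle, and the labels show that it is odd. As in (i), it is $r$-convex. It lies within distance $2r$ of the tails, so it is far from $W$ and from the other pieces.

In both cases the new graph meets each ball of radius $r/2$ in a subtree whose branch vertices belong to $W$. This subtree has at most $2\kappa+2$ leaves, and hence at most $(2\kappa+2)(r+1)\le\rho\kappa$ vertices.
\end{proof}

The next lemma also controls the parities of the paths.

\begin{lemma}\label{lem:connect}
There is an absolute constant $K$ with the following property. Let $W$ be $(\rho,\kappa)$-sparse, where $\rho^2\kappa\le\Lambda\le D$ and $K\log D\le\rho\le g/10$. Suppose that we are given disjoint pairs of stubs, each with distinct starts at distance at most $D$. Then the pairs can be joined by paths of length at most $D^K$, internally disjoint from $W$ and from one another, so that the resulting graph is $(\rho/K,\rho^2\kappa)$-sparse. Moreover, the length of each path has the same parity as the distance between its ends.
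\end{lemma}
\begin{proof}
If $H$ has no odd cycle of length at most $D_1=2D^5$, then the paths from Lemma~\ref{lem:round}(i) have the required parities. Otherwise apply Lemma~\ref{lem:round}(ii), with $D_1$ in place of $D$, to one stub from each pair. On each odd cycle choose two vertices that divide it into arcs of length at least $g/3$. Apply Lemma~\ref{lem:round}(i), with $D_1^6$ in place of $D$, to join the two stubs of the pair to these two vertices. Keep the arc that gives the required parity and delete the interior of the other. Convexity is preserved, because the deleted arc is long and its internal vertices have degree two. For large $K$, condition~\eqref{eq:range} holds in every application.
\end{proof}

\section{Proof of Theorem~\ref{thm:terminals}}\label{sec:main}
Choose absolute constants $K\ll A_1\ll A_2\ll A_3\ll C_0$, each sufficiently large in terms of the previous ones, where $K$ is given by Lemma~\ref{lem:connect}. Put
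\begin{gather*}
a=\lceil A_1\lambda\rceil,\qquad s=\lceil A_2\lambda\rceil,\qquad w=\lceil A_3\lambda\rceil,\qquad b=s/(20K),\\
L=3^{16a},\qquad Q=L^3,\qquad J=4Q,\qquad B=3^{5s}.
\end{gather*}
We call the vertices of $Z$ \emph{terminals}. We shall use Sekanina's theorem~\cite{Sek} that the vertices of a connected graph can be ordered so that consecutive vertices have distance at most three.

\subsection{The scaffold}
\paragraph{The absorber.}
Choose a maximal set of \emph{centres} with pairwise distances greater than $s$. Joining centres at distance at most $2s+1$ gives a connected graph. So the centres can be listed as $c_1,c_2,\ldots$ with $d(c_j,c_{j+1})\le7s$. Define $\pi(c_j)\in\mathbb Z_2$ by $\pi(c_1)=0$ and $\pi(c_{j+1})=\pi(c_j)+d(c_j,c_{j+1})$.

If $H$ is not bipartite, then some two centres $c,c'$ at distance at most $2s+1$ satisfy $\pi(c)+\pi(c')\ne d(c,c')$ in $\mathbb Z_2$. Otherwise, giving each vertex $v$ the colour $\pi(c)+d(c,v)$ for a nearest centre $c$ would be a proper $2$-colouring. Fix one such pair and call it \emph{special}.

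The sphere of radius $\lfloor s/4\rfloor$ around a centre contains at least $3^{s/8-1}$ vertices with pairwise distances greater than $s/5$. At most one of them is within distance $s/10$ of $Z$. From the others choose $\binom J2$ \emph{crossings} $x_{ij}=x_{ji}$ and $2J$ \emph{sockets} $y_i,y_i'$, where $1\le i,j\le J$ and $i\ne j$. All these vertices, together with the terminals, form an edgeless $(s/20,1)$-sparse subgraph. One application of Lemma~\ref{lem:connect}, with $D=\Lambda$, adds the following paths.
\begin{itemize}
\item For each centre and each $i$, a \emph{lane} from $y_i$ to $y_i'$ through the crossings $x_{ij}$ in order of $j$. Each segment between consecutive chosen vertices has even length. The $J$ lanes of a centre form its \emph{router}.
\item For each two consecutive centres, $Q+2$ \emph{bridges} between their sockets, and for the special pair, if any, $Q$ further bridges. A bridge between $c$ and $c'$ has length congruent to $d(c,c')$ modulo $2$.
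\item For each terminal, two \emph{leads} from it to sockets of a nearest centre.
\end{itemize}
Each centre serves at most one terminal, so we can use every socket for at most one bridge or lead and leave a socket of every router unused. The unused sockets are \emph{open}. The resulting graph $W_1$ is the \emph{absorber}. It is $(b,\lambda^3)$-sparse, and every vertex of $H$ is within distance $2s$ of an open socket.

\paragraph{The hubs.}
Choose a maximal set of \emph{doors}, which are vertices at distance more than $3a$ from one another and from $W_1$. A ball of radius $4a$ has at least $3^{4a}$ vertices, and at most $2\lambda^33^{3a}$ of them are within distance $3a$ of $W_1$. So every vertex is within distance $7a$ of a door, and the doors can be ordered with consecutive distances at most $45a$. Add one edge at each door to $W_1$. The result is $(a,\lambda^3)$-sparse. We now apply Lemma~\ref{lem:connect} three times, with $D=\Lambda$, $D=2\Lambda^K$ and $D=\Lambda$.
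\begin{enumerate}
\item Complete the edge at each door to an even cycle $v_0v_1\cdots v_{2m-1}$, called a \emph{ring}, in which $v_1$ is the door. Indices are taken modulo $2m$, and $m$ may depend on the ring.
\item Add the following paths, called \emph{links}. In each ring, join $v_i$ to $v_{-i}$ for $2\le i\le m-1$; the ring and these links form a \emph{hub}. Join the vertex $v_m$ of each ring, except the last, to the vertex $v_0$ of the next ring. Join each terminal to the vertex $v_{-1}$ of a ring whose door is within distance $7a$ of it.
\item For every edge $xy$ of every link, add a path of odd length from $x$ to $y$, called its \emph{companion}.
\end{enumerate}
The resulting graph $W$ is the \emph{scaffold}. It is $(a/K^3,\Lambda)$-sparse, and in particular it is an induced subgraph. Open sockets have degree one in $W$. Crossings and all vertices of links have degree four, and the other vertices of $W$ have degree two.

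Colour every link red. Colour every companion alternately with both end edges blue, and every lead alternately with a blue edge at the terminal. Each ring will receive one of its two alternating colourings. With either choice, each terminal has one red edge and every other vertex of a link has two.

The \emph{bulk} $H_0$ consists of the edges outside $W$ and their ends. A \emph{pairing} splits the four edges at each vertex of $H_0$ into two pairs, subject to the rule that the two edges of $W$ at a vertex of degree two in $W$ form a pair. There are three choices at each open socket and at each vertex outside $W$. In our final colouring, every pair will contain one edge of each colour.

\subsection{Two random walks}
We first show that the bulk has no large part that is nearly cut off from the doors or from the open sockets. Write $\partial U$ for the set of edges of $H_0$ with exactly one end in $U$.

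\begin{lemma}\label{lem:iso}
Let $X\subseteq V(H_0)$, and suppose that every vertex of $H$ is within distance $\delta\le\Lambda$ of $X$. Then $|U|\le3^\delta\Lambda^5|\partial U|$ for every $U\subseteq V(H_0)\setminus X$.
\end{lemma}
\begin{proof}
Every vertex of $H_0$ starts a free edge. For each $u\in U$, apply Lemma~\ref{lem:couple}(i), with $D=\Lambda$, to free edges at $u$ and at a nearest vertex of $X$. The two probes form a walk in $H_0$ from $u$ to $X$, so they use an edge of $\partial U$.

Each vertex starts at most $3^{\delta+1}$ of these probes, and a probe has at most $5\Lambda^4$ steps. Summed over all initial directed edges, the probability that an ordinary probe traverses a given edge at a given step is at most $2$. So the expected total number of traversals of any edge is at most $60\cdot3^\delta\Lambda^4$.
\end{proof}

We define two walks on directed edges, each of which may be killed.

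The \emph{trail walk} runs in $H_0$. At a vertex of degree two in $H_0$ it continues along the other edge. At any other vertex it takes each of the other edges of $H_0$ with probability $1/3$. Thus it is killed with probability $1/3$ at an open socket.

The \emph{red walk} depends on a pairing. It runs in the multigraph obtained from $H$ by deleting the edges of rings and links and the blue edges of companions, and then doubling the red edges of companions. The two copies of an edge form a pair at both ends. The walk is killed on entering a terminal or a vertex of a ring. At a crossing it takes each of the other three edges with probability $1/3$. Every other non-isolated vertex has two pairs, and the walk takes a random edge of the pair by which it did not arrive.

Both transition matrices have row and column sums at most one, and both are unchanged by reversing all edges and the direction of time. Neither walk backtracks in $H$. Since $W$ is induced, the trail walk makes a choice at least at every second vertex. The red walk uses at most two consecutive edges of $W$, and it takes each edge of $H_0$ with probability at most $1/2$. Short non-backtracking walks are determined by their ends, so either transition matrix $M$ satisfies
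\begin{equation}\label{eq:spread}
M^j(e,f)\le2^{2-\min\{j,\,g/3\}/3}
\end{equation}
for all $e,f,j$. For $j>g/3$ this follows from the case $j=\lfloor g/3\rfloor$ and the bound on the column sums.

\begin{lemma}\label{lem:decay}
From any initial edge, the trail walk survives $B/3$ steps with probability at most $n^{-10}$. For every pairing, the red walk survives $L/3$ steps with probability at most $n^{-10}$.
\end{lemma}
\begin{proof}
For the trail walk, let $X$ be the set of open sockets and let $\delta=2s$. For the red walk, let $X$ be the set of doors and let $\delta=7a$. Put $\gamma=3^{-\delta}\Lambda^{-6}$. For a set $S$ of directed edges, define
\[
\beta=\sum_{e\in S}\Bigl(1-\sum_{f\in S}M(e,f)\Bigr)=\sum_{f\in S}\Bigl(1-\sum_{e\in S}M(e,f)\Bigr).
\]
We claim that $\beta\ge\gamma|S|$.

Call a vertex \emph{leaky} if an edge entering it has a positive term in the first sum, or an edge leaving it has a positive term in the second. Positive terms are at least $1/3$, so there are at most $6\beta$ leaky vertices. Let $U$ consist of the vertices that meet an edge of $S$ and are not leaky. Then $U\cap X=\emptyset$.

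At a vertex of $U$, the set $S$ is closed under transitions both forwards and backwards. From the transition rules, it follows that every edge available to the walk at this vertex belongs to $S$ in at least one direction. So every neighbour along such an edge is in $U$ or is leaky. Hence $U_0=U\cap V(H_0)$ satisfies $|\partial U_0|\le24\beta$. The vertices of $U\setminus U_0$ are crossings, and each has a neighbour that is in $U_0$ or is leaky. By Lemma~\ref{lem:iso},
\[
|S|\le20(|U_0|+6\beta)\le20(24\cdot3^\delta\Lambda^5+6)\beta\le\beta/\gamma,
\]
as claimed.

Cheeger's inequality for the symmetric substochastic matrix $(M+M^{\mathsf T})/2$ now gives $\langle f,Mf\rangle\le(1-\gamma^2/2)\|f\|^2$ for every real vector $f$. With $\sigma=1+\gamma^2/4$, we obtain $\langle f,(I-\sigma M)f\rangle\ge\gamma^2\|f\|^2/4$. So the Perron root of $\sigma M$ is less than one, and $\sum_j\sigma^jM^j=(I-\sigma M)^{-1}$ has norm at most $4/\gamma^2$. All terms are nonnegative, so each row sum of $M^j$ is at most $16n\gamma^{-2}\sigma^{-j}$. This is at most $n^{-10}$ for $j\ge\Lambda^2/\gamma^2$, which covers both assertions.
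\end{proof}

\subsection{Dividing the bulk into blocks}
A pairing decomposes $H_0$ into maximal trails in which consecutive edges are paired. We call these trails \emph{blocks}.

\begin{lemma}\label{lem:blocks}
There is a pairing for which every block is a $w$-convex path of length less than $B$ between two open sockets.
\end{lemma}
\begin{proof}
Choose the pairing uniformly and independently at each vertex. Consider the non-backtracking walks in $H_0$ that have length $B$, or that have length more than $w$ and ends at distance at most $w$. Call such a walk \emph{bad} if no proper subwalk is of either kind. A bad walk has at most $B$ edges and distinct internal vertices. Its bad event is that all its consecutive edges are paired. The probability of this event is the probability that the trail walk follows it.

Fix a vertex $v$. To specify a bad walk through $v$, choose an edge entering $v$ and the numbers of steps before and after this edge. There are at most $4B^2$ choices. The two sides are trail walks, one of them reversed. For a walk of the first kind, one side has at least $B/3$ steps, and Lemma~\ref{lem:decay} applies. A walk of the second kind has length at least $g-w$, so one side has at least $g/3$ steps. Given the other side, its last edge is one of at most $8\cdot3^w$ directed edges, and~\eqref{eq:spread} applies. Hence
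\[
\theta_v\le4B^2\bigl(n^{-10}+8\cdot3^w2^{2-g/9}\bigr)\le\frac1{4B}.
\]
By Lemma~\ref{lem:lll}, there is a pairing for which no bad event occurs. Its blocks are $w$-convex paths of length less than $B$. A block can end only where an edge of $H_0$ is paired with an edge of $W$, that is, at an open socket.
\end{proof}

We fix this pairing from now on.

\subsection{Colouring the blocks}
Put $\varepsilon=1/L$. Independently for each block, declare it \emph{reserved} with probability $\varepsilon$, and otherwise give it a random one of its two alternating colourings.

A walk in $H$ is \emph{admissible} if the red walk can follow it. Consider the admissible walks that have length $L$, or repeat a vertex, or contain two edges of the same block. Call such a walk \emph{bad} if no proper subwalk is of one of these kinds. Its bad event is that each of its edges in $H_0$ is red or lies in a reserved block. This event involves at most $L$ blocks.

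\begin{lemma}\label{lem:red}
For every block, the probabilities of the bad events that involve it sum to at most $L^{-3}$.
\end{lemma}
\begin{proof}
The edges of the absorber may later receive either colour, so we first show that the red walk uses few of them. Let $\nu$ be the number of edges of $W_1$ used in its first $L$ steps. These edges occur in runs of length at most two. After leaving $W_1$, the walk cannot return to it for $b$ steps, by convexity. At any later step, condition on the position $\lfloor b/2\rfloor$ steps earlier. At most $\lambda^3$ vertices of $W_1$ are within reach. By~\eqref{eq:spread}, the probability of another run is therefore at most $16L\lambda^32^{-b/7}\le10^{-3}$. It follows that $\mathbb E\,9^\nu\le100$.

Give an admissible walk the \emph{weight} $2^{-k}$, where $k$ is the number of its edges in $H_0$, not counting its first edge. The red walk follows it with probability at least $3^{-\nu}$ times its weight. Let $\mathcal E$ be a set of admissible walks with the same first edge and the same length, at most $L$. By the Cauchy--Schwarz inequality,
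\begin{equation}\label{eq:weight}
\text{the total weight of $\mathcal E$ is at most }10\sqrt{\Pr(\text{the red walk follows a member of $\mathcal E$})}.
\end{equation}

Now take a bad walk with $k$ edges in $H_0$. Apart from the last edge of the walk, these lie in distinct blocks. So its bad event has probability at most $((1+\varepsilon)/2)^{k-1}\le6\cdot2^{-k}$. Split the walk at one of its edges in $H_0$ into two admissible walks that begin with the two orientations of that edge. Then $2^{-k}$ is at most the product of their weights.

For a given block, there are at most $2BL^2$ choices of the directed edge and the two lengths. By~\eqref{eq:weight}, the shorter side has total weight at most $10$. If the bad walk has length $L$, then the longer side has total weight at most $10n^{-5}$, by Lemma~\ref{lem:decay}.

Otherwise the walk is closed, or its first and last edges lie in the same block. Its length is then more than $w$. Indeed, a shorter walk of the latter kind would lie inside the block by convexity, and would not be admissible. So the longer side has at least $w/3$ steps. Given the shorter side, its last edge is one of at most $2B$ directed edges. By~\eqref{eq:spread} and~\eqref{eq:weight}, the required sum is at most
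\[
1200\,BL^2\Bigl(n^{-5}+\sqrt{2B\cdot2^{2-w/9}}\Bigr)\le L^{-3}.\qedhere
\]
\end{proof}

By Lemma~\ref{lem:lll}, we may condition on the absence of bad events. It remains to colour the reserved blocks and the absorber. At a socket, call the edge paired with the lane edge \emph{external}. Every external edge is an end edge of a block, a bridge or a lead.

\begin{lemma}\label{lem:balance}
There is an outcome with no bad event in which the bridges and the reserved blocks can be coloured alternately so that exactly $J$ of the $2J$ external edges of every router are red.
\end{lemma}
\begin{proof}
Set aside two bridges between each two consecutive centres. Call the remaining bridges and all the blocks \emph{threads}. Define a multigraph $F$ on the pairs $(c,i)$, where $c$ is a centre and $i\in\mathbb Z_2$. A thread of length $\ell$ between the routers of $c$ and $c'$ has two \emph{lifts}, which join $(c,i)$ to $(c',i+\ell)$ for $i=0,1$. Every degree in $F$ is even.

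An alternating colouring of a thread orients its lifts in opposite directions. If its end edge at $c$ is red, then the lift at $(c,0)$ points outwards and the lift at $(c,1)$ points inwards; if it is blue, the reverse holds. Call outdegree minus indegree the \emph{excess}. Let $q(c,0)=-q(c,1)$ be the number of red minus the number of blue external edges at $c$ that belong to leads. These numbers are even, and $\sum|q|\le4|Z|\le Q/2$.

The bridges between consecutive centres lift to two paths, $\{(c,\pi(c))\}$ and $\{(c,\pi(c)+1)\}$, with every edge of multiplicity $Q$. If $H$ is not bipartite, then the $Q$ bridges of the special pair join these paths. If $H$ is bipartite, then the two paths span the two components of $F$. In that case the leads from a terminal contribute $2$ or $-2$ to a component according to the side of the terminal. In both cases $q$ sums to zero on each component, and every cut of a component contains at least $Q$ lifts of bridges.

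We want to orient the lifts of the bridges and the reserved blocks so that the total excess at every vertex is $-q$. Hakimi's theorem~\cite{Hak} states that a multigraph has an orientation with excess $\varphi$ if and only if $\varphi$ has the parity of the degree at every vertex, $\varphi$ sums to zero, and $\varphi(S)$ is at most the size of the cut at $S$ for every vertex set $S$. Only the last condition needs checking.

Let $S$ be a nonempty proper subset of a component. Suppose that its cut contains $k_0\ge Q$ lifts of bridges and $k_1$ lifts of blocks, and put $k=k_0+k_1$. For a block with a lift in the cut, let $Y$ be the number of such lifts if the block is reserved, and its contribution to the excess of $S$ otherwise. The condition holds if $\sum Y\ge-k_0/2$. Before conditioning, these variables are independent, lie in $[-2,2]$, and have total expectation $\varepsilon k_1$. By Hoeffding's inequality, the condition fails with probability at most $e^{-\varepsilon^2k/8}$. After conditioning, Lemmas~\ref{lem:lll} and~\ref{lem:red} give the bound
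\[
e^{4k/L^3}e^{-\varepsilon^2k/8}\le e^{-\varepsilon^2k/10}.
\]
Since $\varepsilon^2Q/10=L/10\ge\Lambda^{3/2}$, Lemma~\ref{lem:cuts} shows that some outcome satisfies all the conditions. Fix it and the resulting orientation.

If the two lifts of a thread point in opposite directions, colour it accordingly. Otherwise leave it uncoloured; it then contributes equally to the excesses at $(c,0)$ and $(c,1)$, for every $c$. Subtracting the equations for these two vertices shows that every router has equally many red and blue external edges so far. So the uncoloured threads, together with the bridges that were set aside, form a connected multigraph on the routers with all degrees even. Follow an Euler tour of this multigraph and colour the underlying edges of $H$ alternately. Every router now has $J$ red external edges, except that the first router of the tour might have $J\pm1$.

A parity count excludes this exception. Altogether there are $J$ times the number of routers, plus $|Z|$, blocks, bridges and leads, and this number is even. An even number of them have odd length. This is because $H$ has an even number of edges, and its other edges split into even lane segments, rings, and even cycles formed by a link edge and its companion. So an even number of them have even length. A block, bridge or lead has an odd number of red external edges exactly when its length is even. Hence the total number of red external edges is even, and so is $J$.
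\end{proof}

\subsection{From the colouring to a Hamilton cycle}
We next colour the lanes. A lane segment has even length, so each of its alternating colourings has one red end and one blue end. Regard it as directed from the red end to the blue end. The lane edge at a socket must differ in colour from the external edge. By Lemma~\ref{lem:balance}, this makes $J$ sockets of each router sources and the other $J$ sinks.

Direct every lane with one source and one sink from the source to the sink. Match the lanes with two sources to the equally many lanes with two sinks. In each matched pair, direct the first lane towards their common crossing and the second away from it. Every crossing then has indegree and outdegree two, so it meets two red edges.

Now give the rings any alternating colourings. Every pair contains one red edge, so the terminals have red degree one and all other vertices have red degree two. Thus the red edges and $N$ form a $2$-factor of $H+N$.

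Every cycle of this $2$-factor contains a vertex of a ring. Otherwise it contains no edge of a link, and hence no terminal. It never uses two paired edges consecutively, so it is an admissible closed walk. It therefore contains a bad walk all of whose edges are red, and we have excluded this.

Finally, choose the colourings of the rings to minimize the number of cycles. The red edges of a hub form two paths that cover its ring. If $v_0v_1$ is red, then one path is this edge, and the other runs through $v_{-1},v_{-2},v_2,v_3,v_{-3},\ldots$ to $v_m$. In the other colouring, by symmetry, the paths join $v_0$ to $v_{-1}$ and $v_1$ to $v_m$. If the two paths belonged to different cycles, then changing the colouring of the ring would merge these cycles. So each ring has all its vertices on one cycle. The links between consecutive rings show that this is the same cycle for all rings. It is therefore a Hamilton cycle of $H+N$ containing $N$.\qed

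\section{Vertex-transitive graphs}\label{sec:vt}
\subsection{Joining the components}
\begin{proof}[Proof of Theorem~\ref{thm:general}]
Let $C$ be sufficiently large in terms of $C_0$, and let $H$ be the invariant subgraph. Its components are isomorphic and vertex-transitive. If $H$ is connected, apply Theorem~\ref{thm:terminals} with $Z=\emptyset$. Otherwise we construct a set $Y$ of edges between components that connects them all, and whose ends in each component form a set $Z$ as in Theorem~\ref{thm:terminals}.

If the components are bipartite, let the \emph{classes} be their sides, and write $\xi^*$ for the side opposite to $\xi$. Otherwise let the classes be the components, and put $\xi^*=\xi$. All classes have the same size $h$, and $h\ge3^{C\lambda/3}$ by the girth condition.

Choose $\Gamma$-orbits $O_1,\ldots,O_k$ of directed edges between different components of $H$ that together make $H$ connected. Each new orbit can be chosen to at least double the common order of the components, so we may take $k\le2\Lambda$. The orbit $O_i$ has the same indegree and outdegree $d_i$ at every vertex. Form a weighted directed multigraph $\mathcal D$ on the classes as follows. An edge of $O_i$ from the class $\xi$ to the class $\zeta$ gives an arc of weight $1/d_i$ from $\xi$ to $\zeta^*$. There are no loops, and each orbit contributes in-weight and out-weight $h$ at every class. So every cut has the same weight in both directions.

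This weight is at least $h$ whenever it is positive. To see this, take an orbit with an arc in the cut. The simple graph underlying its arcs is vertex-transitive, and all its edges carry the same total weight. The edge-connectivity of a connected vertex-transitive graph equals its degree~\cite[Lemma~3.3.3]{GR}. So the cut has total weight at least $2h$.

Put $p=\Lambda^2/h$. Independently, make each edge of $O_i$ \emph{mandatory} with probability $p/d_i$ and \emph{optional} with probability $10p/d_i$, and otherwise discard it. For two distinct directed edges with ends at distance less than $C_0\lambda$ in $H$, let the bad event be that both are kept. If $e$ is kept with probability $p_e$, then
\[
\theta_e\le88\cdot3^{C_0\lambda}kp\cdot p_e\le p_e/\Lambda.
\]
By Lemma~\ref{lem:lll}, we may condition on the absence of bad events.

Consider a cut of a component of $\mathcal D$ with weight $\mu/p$ in each direction, so that $\mu\ge\Lambda^2$. We ask that in each direction it contain between $\mu/2$ and $2\mu$ mandatory arcs, and between $5\mu$ and $20\mu$ optional arcs. By Chernoff's inequality and Lemma~\ref{lem:lll}, this fails with probability at most $8e^{-\mu/8}e^{88\mu/\Lambda}\le e^{-\mu/10}$. By Lemma~\ref{lem:cuts}, some outcome satisfies it for all cuts of all components.

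In this outcome, the number of mandatory arcs entering any set is at most the number of kept arcs leaving it. By Hoffman's circulation theorem~\cite[Theorem~11.2]{Sch}, there is a set $Y$ of kept arcs that contains all mandatory arcs and has equal indegree and outdegree at every class. Regard $Y$ as a set of edges of $G$. It connects all components of $H$, because the mandatory arcs connect each component of $\mathcal D$.

The ends of $Y$ in a component are distinct and have pairwise distances at least $C_0\lambda$. There are at most $88k\Lambda^2\le\Lambda^4$ of them. The number of ends in the class $\xi$ is $d_Y^+(\xi)+d_Y^-(\xi^*)$. This number is the same for $\xi$ and $\xi^*$, and it is even if $\xi=\xi^*$. So Theorem~\ref{thm:terminals} applies to every component.

Applying it with arbitrary matchings gives a $2$-factor of $G$ whose edges outside $H$ are exactly those of $Y$. Take such a $2$-factor with the fewest cycles, and fix a component of $H$. The parts of the cycles outside this component define a perfect matching $N$ on its terminals. By Theorem~\ref{thm:terminals}, we can change the edges inside the component so that all cycles meeting it become one cycle. By minimality, every component meets only one cycle. Since $Y$ connects the components, the $2$-factor is a Hamilton cycle.
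\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
For a $4$-regular vertex-transitive graph, apply Theorem~\ref{thm:general} to the graph itself. For a Cayley graph of degree at least four, the generating set has a subset of size four that is closed under inversion. It consists of two inverse pairs, or one pair and two involutions, or four involutions. This subset defines a $4$-regular spanning subgraph that is invariant under left multiplication, and Theorem~\ref{thm:general} applies.\qed

\section{Concluding remarks}\label{sec:remarks}
Since Theorem~\ref{thm:general} needs only a small girth, it applies to random Cayley graphs without any information about their spectra.

\begin{corollary}\label{cor:random}
Fix $k\ge2$ and choose $k$ independent uniformly random elements of the symmetric group $S_m$. With probability tending to one as $m\to\infty$, the Cayley graph of the group that they generate has a Hamilton cycle.
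\end{corollary}
\begin{proof}
With probability tending to one, the first two elements satisfy no nontrivial relation of length less than $cm^{1/3}$, for an absolute constant $c>0$~\cite{GHSSV,Ebe}. Since $\log\log m!=O(\log m)$, Theorem~\ref{thm:general} applies.
\end{proof}

Two restrictions remain. The first is the role of degree four, where a pairing produces blocks that can be coloured independently. We do not know a substitute in cubic graphs, and it would be interesting to extend Theorem~\ref{thm:main} to all vertex-transitive graphs of degree at least three.

The second is the dependence of the girth on $n$. It arises because the paths in Lemma~\ref{lem:connect} have polylogarithmic length and must be kept apart. We expect that an absolute constant suffices. Graphs of bounded degree and bounded girth appear to need a different idea, even for a cycle of length $(1-o(1))n$.

\end{document}
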